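\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}[conjecture]{Question}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cint}{\int^{*}}

\title{The Zig-zag Graphs Maximize the Feynman Period\\ in $\phi^4$ Theory at Large Loop Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among the primitive graphs of scalar $\phi^4$ theory with a given loop number, the zig-zag graph has the largest Feynman period in all available data. We prove that it is the largest for every sufficiently large loop number, and that every other completed graph falls short by a fixed factor. Moreover, the ratio of a period to the zig-zag period decays exponentially in the number of zig-zag strips needed to cover the graph. We also prove, for every $\ell\geq 3$, that a primitive graph with $\ell$ loops has period at most $6\zeta(3)\,4^{\ell-3}$. The base $4$ is optimal.

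The proofs rest on a sharp integral inequality for five points in four dimensions. It allows the vertices of an arbitrary primitive graph to be integrated out one at a time.
\end{abstract}

\section{Introduction}

\subsection{Background}

A $4$-point $\phi^4$ graph $H$ arises by deleting a vertex from a $4$-regular graph, its \emph{completion}. Suppose $H$ has $N$ edges, and let $\Psi_H=\sum_T\prod_{e\notin T}\alpha_e$ be its Kirchhoff polynomial, a sum over spanning trees. The \emph{Feynman period} of $H$ is
$$\int_{\alpha_i\geq0}\frac{\dd\alpha_1\cdots\dd\alpha_{N-1}}{\Psi_H^2|_{\alpha_N=1}} .$$
It converges precisely when $H$ has no subdivergences \cite{BEK}, and it depends only on the completion \cite{Census}. These numbers give the contributions of subdivergence-free graphs to the beta function of the theory.

We work with completions throughout. Call a $4$-regular graph $G$ on $n\geq5$ vertices \emph{primitive} if every edge cut with at least two vertices on each side has at least six edges. Such a graph is simple, and contains no $K_4$ if $n\geq6$. Its decompletions have $\ell=n-2$ loops, and we write $P(G)$ for their common period.

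Since periods are rarely computable, one would like to read their properties from the graph. Crump's thesis \cite{Crump} studies three invariants designed for this purpose. The extended graph permanent and the $c_2$ invariant are arithmetic, while the Hepp bound concerns the size of the period. Size is the subject of this paper.

\subsection{The size of the Feynman period}

The completed \emph{zig-zag graph} $Z_n$ is the circulant $C^n_{1,2}$. Its vertices are the residues modulo $n$, adjacent when they differ by $1$ or $2$. Its period was conjectured by Broadhurst and Kreimer \cite{BK} and determined by Brown and Schnetz.

\begin{theorem*}[\cite{BS}] With $\ell=n-2$,
\begin{equation}\label{zz}
P(Z_n)=\frac{4(2\ell-2)!}{\ell!\,(\ell-1)!}\left(1-\frac{1-(-1)^\ell}{2^{2\ell-3}}\right)\zeta(2\ell-3)\sim\frac{4^\ell}{\sqrt{\pi}\,\ell^{3/2}} .
\end{equation}
\end{theorem*}

The zig-zag heads each loop order in the census of Schnetz \cite{Census}, and it stands far above the other graphs in the numerical survey of Balduf \cite{Balduf}. The following statement is therefore widely expected.

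\begin{conjecture}\label{conj} Every primitive graph $G$ on $n$ vertices satisfies $P(G)\leq P(Z_n)$. \end{conjecture}

Panzer and Yeats \cite{PY} proved a combinatorial counterpart: the zig-zags minimize the Martin invariant, and small values of that invariant are observed to accompany large periods. For the period itself, de Calan and Rivasseau \cite{CR} proved a bound of the form $K^\ell$ (see also \cite{FMRS}). To our knowledge, the optimal $K$ was not known. The Hepp bound \cite{Hepp} is explicit but far from sharp. For the eleven-loop zig-zag it is $667807932$ \cite{Crump}, while the period is about $67184$.

\subsection{Outline of the paper}

Section~\ref{position} recalls the position space form of the period, and Section~\ref{ineq} proves the two inequalities on which everything else depends. In Section~\ref{broken} we introduce the broken period, an upper bound for the period that behaves well when a vertex is split off. It gives the optimal exponential bound.

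\begin{theorem*}[Theorem~\ref{four}] A primitive graph with $\ell\geq3$ loops has period at most $6\zeta(3)\,4^{\ell-3}$. \end{theorem*}

A \emph{strip} is a sequence of distinct vertices $x_1,\dots,x_m$, $m\geq1$, in which $x_i$ is adjacent to $x_j$ whenever $1\leq|i-j|\leq2$. Let $k(G)$ be the least number of strips that partition $V(G)$. Section~\ref{decay} shows that the broken period decays with $k(G)$. In Section~\ref{zigzag} we recover the factor $\ell^{-3/2}$ of~\eqref{zz} and reach our main results.

\begin{theorem*}[Theorem~\ref{stability}] There are constants $C,c>0$ such that $P(G)\leq Ce^{-c\,k(G)}P(Z_n)$ for every primitive graph $G$ on $n$ vertices. \end{theorem*}

\begin{theorem*}[Theorem~\ref{main}] There are $\theta<1$ and $n_0$ such that $P(G)\leq\theta\,P(Z_n)$ for every primitive graph $G\not\cong Z_n$ on $n\geq n_0$ vertices. \end{theorem*}

Thus Conjecture~\ref{conj} holds at all but finitely many loop orders. The proof uses compactness and gives no value for $n_0$, so the remaining loop orders are not settled here.

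\section{A brief introduction to position space}\label{position}

Let $S$ be the unit sphere in $\R^5$. We write $|xy|$ for Euclidean distance, and $\mathrm{d}x$ for surface measure divided by $\pi^2$. A M\"obius transformation $g$ of $S$ has a conformal factor $|g'|$, with
$$|g(x)g(y)|^2=|g'(x)|\,|g'(y)|\,|xy|^2,\qquad \mathrm{d}g(x)=|g'(x)|^4\dd x.$$
Stereographic projection obeys the same rules, so our integrals may also be read in $\R^4\cup\{\infty\}$.

A function $f$ of distinct points is \emph{covariant}, with degree $d_i$ in $x_i$, if
$$f(gx_1,\dots,gx_N)=f(x_1,\dots,x_N)\prod_i|g'(x_i)|^{-d_i}.$$
Integrating over a variable of degree $4$ preserves covariance. The M\"obius group acts transitively on triples of distinct points, with compact stabilizers. Hence a covariant function of three points is determined by its degrees up to a constant factor.

Let $f\geq0$ have degree $4$ in every variable. Integrating over all variables but three, say $a,b,c$, leaves a multiple of $(|ab||bc||ca|)^{-4}$. We denote the coefficient by $\cint f\in[0,\infty]$. It does not depend on which three variables are kept. Indeed, let $\chi$ and $\chi'$ be one function of a triple evaluated on two choices of variables, normalized so that $\int\chi(gx)\dd g=1$. Since the group is unimodular,
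$$\int\chi f\dd x=\iint\chi(x)\chi'(gx)f(x)\dd g\dd x=\int\chi' f\dd x .$$

We use the same letter for a vertex and for its position. Give the edges of a graph non-negative weights $w_{xy}$ summing to $4$ at each vertex. Its \emph{integrand} is $\prod|xy|^{-2w_{xy}}$.

\begin{theorem}[\cite{Census}; see \cite{GFE,Five} for weights]\label{power} The integral $\cint$ of this integrand is finite if and only if every edge cut with at least two vertices on each side has weight greater than $4$. For a primitive graph $G$ with all weights $1$, it equals $P(G)$. \end{theorem}

\section{Two inequalities}\label{ineq}

For points $p,q$ and a triple $z=\{a,b,c\}$ of distinct points, put
$$\psi_{pq}(x)=\frac{|pq|}{|xp|\,|xq|},\qquad \rho_z=\psi_{ab}\psi_{bc}\psi_{ca},\qquad \triangle(z)=\frac1{|ab|\,|bc|\,|ca|}.$$
Three edges from $x$ to $z$ contribute $\triangle(z)\rho_z(x)$ to an integrand. The factor $\triangle(z)$ is that of a triangle with weights $\frac12$.

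The function $\rho_z$ lies in $L^{4/3}(S)$. The M\"obius group acts isometrically on this space by $(U_g\rho)(gx)=|g'(x)|^{-3}\rho(x)$, and $U_g\rho_z=\rho_{gz}$.

\begin{lemma}\label{start} Let $F(z,z')=\iint\rho_z(x)\,|xy|^{-2}\rho_{z'}(y)\dd x\dd y$. Then $F\leq6\zeta(3)$. For fixed $z$, $F(z,z')\to0$ as $z'$ leaves every compact set of triples of distinct points. \end{lemma}

\begin{proof} The kernel $|xy|^{-2}$ is positive definite, and $F(z,z)=P(K_5)=6\zeta(3)$. The bound is therefore the Cauchy--Schwarz inequality. The function $\int\rho_z(x)|xy|^{-2}\dd x$ has only logarithmic singularities, so it lies in $L^4$. As $g\to\infty$, the mass of $(U_g\rho_z)^{4/3}$ concentrates on sets of vanishing measure, so $U_g\rho_z\to0$ weakly in $L^{4/3}$. This gives the limit. \end{proof}

The second inequality concerns the M\"obius invariant quantity
$$\kappa(pq;z)=\frac14\int\psi_{pq}(x)\rho_z(x)\dd x .$$
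When $p,q\in z$, it is evaluated by the star-triangle relation \cite{DPP}. We show that this case is the maximum.

\begin{theorem}\label{five} The function $\kappa$ is continuous, and vanishes when $p=q$. It satisfies $\kappa\leq1$, with equality if $p$ and $q$ are two of the points of $z$. If $\kappa(pq;z)=1$, then $p$ and $q$ lie on the circle through $z$. \end{theorem}

\begin{proof} Regard $\R^4\cup\{\infty\}$ as the boundary of hyperbolic space $\{(m,y):m\in\R^4,\ y>0\}$. For $o=(m,y)$ let $Q_o(x)=y/(y^2+|x-m|^2)$. Let $\Delta$ be the ideal triangle with vertices $z$. We claim that
\begin{equation}\label{ideal}\rho_z(x)=4\int_\Delta Q_o(x)^3\dd A(o),\end{equation}
where $\mathrm{d}A$ is hyperbolic area. Both sides transform alike, so we may assume that $z$ spans a Euclidean triangle with circumcentre $0$, circumradius $R$ and area $\alpha$. Feynman parameters give
$$\frac1{|xa|^2|xb|^2|xc|^2}=\frac1\alpha\int\frac{\mathrm{d}^2m}{(y^2+|x-m|^2)^3},\qquad y^2=R^2-|m|^2,$$
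with $m$ running over that triangle. Now~\eqref{ideal} follows from $|ab||bc||ca|=4R\alpha$ and $\mathrm{d}A=Ry^{-3}\dd^2m$.

Suppose $p\neq q$, and let $\delta(o)$ be the distance from $o$ to the geodesic $pq$. If $q=\infty$, then $\psi_{pq}(x)=1/|x-p|$ and $\sinh\delta=|m-p|/y$. One more Feynman parameter gives
$$\int\psi_{pq}\,Q_o^3\dd x=\frac14\int_0^1\sqrt{\frac{1-t}t}\,(1+t\sinh^2\delta)^{-3/2}\dd t.$$
Hence
\begin{equation}\label{kappa}
\kappa(pq;z)=\frac14\int_0^1\sqrt{\frac{1-t}t}\,A_t\dd t,\qquad A_t=\int_\Delta(1+t\sinh^2\delta)^{-3/2}\dd A .
\end{equation}
As $\Delta$ has finite area, continuity follows by bounded convergence. This includes $p=q$, where $\delta\to\infty$.

Suppose the geodesic $pq$ does not lie in the plane of $\Delta$. Its nearest-point projection to that plane is contained in a geodesic, as one sees in the Klein model. Replacing $pq$ by this geodesic strictly decreases $\delta$ almost everywhere on $\Delta$, and so strictly increases $\kappa$.

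It remains to treat five points on one circle. Take them on the real line, with $p=0$ and $q=\infty$. For the triangle with vertices $a<b$ and $\infty$, integrating over the height gives
$$A_t(a,b)=\int_a^b\frac{\mathrm{d}m}{\sqrt{(m-a)(b-m)+tm^2}}=\frac2{\sqrt{1-t}}\arctan\left(\sqrt{\frac{1-t}t}\;\frac{b-a}{|a|+|b|}\right).$$
This is non-decreasing in the interval $[a,b]$. Its maximum is $2\arccos(\sqrt t)/\sqrt{1-t}$, attained whenever $a\leq0\leq b$. For finite vertices $a<b<c$ we have
$$A_t=A_t(a,b)+A_t(b,c)-A_t(a,c)\leq A_t(b,c).$$
In all cases, then, $\kappa\leq\frac12\int_0^1t^{-1/2}\arccos\sqrt t\dd t=1$, with equality when $0,\infty\in z$. \end{proof}

\section{The broken period}\label{broken}

\subsection{States and steps}

\begin{definition} A \emph{state} $s=(G,u,v)$ is a primitive graph with an ordered pair of adjacent vertices. The other vertices are \emph{ordinary}. Let $z(s)$ be the three ordinary neighbours of $v$, and $z^*(s)$ those of $u$. To \emph{break} the edge $uv$ is to pass to the integrand
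$$I_s=\triangle(z(s))\,\triangle(z^*(s))\prod_{xy\in E(G-u-v)}|xy|^{-2}.$$
The \emph{broken period} is $\lambda(s)=4^{5-n}\cint I_s$, where $n=|V(G)|$. The state is \emph{protected} if $z^*(s)$ spans at least two edges. \end{definition}

Exchanging $u$ and $v$ does not change $\lambda$. Integrating over $u$ and $v$ in the integrand of $G$ leaves $F(z^*(s),z(s))\,I_s$, so Lemma~\ref{start} gives
\begin{equation}\label{cold} P(G)\leq6\zeta(3)\,4^{n-5}\lambda(s). \end{equation}

\begin{definition} Let $z(s)=\{p,q,r\}$. Delete $v$, and add the edges $pq$ and $ur$. If the resulting graph $G'$ is primitive, we call the passage to $s'=(G',u,r)$ a \emph{step}. It \emph{absorbs} $r$ and \emph{creates} $pq$. The step is \emph{exact} if $p,q\in z(s')$, and \emph{inexact} otherwise. \end{definition}

An exact step is the familiar double triangle operation. Since $G'$ is simple, an absorbed vertex is never adjacent to $u$ in $G$. Hence $z^*$ is unchanged by a step, and protected states stay protected.

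Comparing factors, every step satisfies
\begin{equation}\label{factor} I_s=\psi_{pq}(r)\,\rho_{z(s')}(r)\,I_{s'} . \end{equation}
We integrate over $r$. By Theorem~\ref{five}, $\lambda(s)\leq\lambda(s')$, with equality for an exact step. When $\lambda(s')$ is finite, fix the positions of $z^*$ and let $\E_{s'}$ denote expectation for the probability density proportional to $I_{s'}$. Then
\begin{equation}\label{step}\lambda(s)=\lambda(s')\,\E_{s'}\big[\kappa(pq;z(s'))\big].\end{equation}

\begin{example} Every state on $K_5$ has $\lambda=1$. For $n\geq6$, the state $(Z_n,0,2)$ has $z=\{1,3,4\}$. Absorbing $3$ is an exact step, and leads to a copy of $(Z_{n-1},0,2)$. Therefore $\lambda(Z_n,0,2)=1$ for all $n$. \end{example}

\subsection{An exponential bound}

We need to know when a step exists. Two adjacent vertices are \emph{twins} if their other three neighbours agree. The next lemma is a splitting-off result of a standard kind; for related results see \cite{BJ,DFMP}.

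\begin{lemma}\label{split} Let $G$ be primitive with $n\geq6$, and let $v$ have neighbours $y_1,\dots,y_4$. Suppose that none of the three graphs formed by deleting $v$ and joining its neighbours in pairs is primitive. Then $v$ has a twin. \end{lemma}

\begin{proof} Take a nontrivial cut with at most four edges in one of the three graphs. It must separate one pair from the other. Otherwise, placing $v$ on a side containing at least two of the $y_i$ would give a cut of the same size in $G$. We thus obtain three cuts of $G-v$, each with at most four edges.

Recording sides maps $V(G-v)$ to the cube $\{0,1\}^3$, with the $y_i$ at mutual distance $2$. Let $A_i$ be the fibre containing $y_i$, and $B_i$ the antipodal fibre. The Hamming lengths of the edges of $G-v$ sum to at most $12$. Each edge is at least as long as the number of sets $A_i$ that it leaves. Further, $A_i$ is left by three edges of $G-v$ if it is a single vertex, and by at least five otherwise. So equality holds throughout. It follows that $A_i=\{y_i\}$, that no edge joins two different sets $B_i$, and that no edge joins $y_i$ to $B_i$.

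A nonempty $B_i$ therefore has at most three outside neighbours. It cannot be a single vertex, so at least six edges leave it. Suppose that $B_3$ and $B_4$, say, are both nonempty. Then each receives exactly six of the twelve edge ends at the $y_i$. All three edges at $y_3$ go to $B_4$, so only four edges of $G$ leave $B_4\cup\{y_3\}$, a contradiction. We may thus assume that $B_1,B_2,B_3$ are empty. Then $y_4$ is adjacent to $y_1,y_2,y_3$. \end{proof}

\begin{corollary}\label{stuck} Suppose $s=(G,u,v)$ has $n\geq6$ and admits no step. Then $s$ is not protected, and one of the following holds.
\begin{enumerate}
\item The state $(G,v,u)$ is protected.
\item Deleting $u,v$ and adding a triangle on $z(s)$ gives a primitive graph. Any state $s^\circ$ on this graph satisfies $\lambda(s)\leq\frac12\lambda(s^\circ)$.
\end{enumerate}
\end{corollary}

\begin{proof} Suppose first that $v$ has a twin $r\neq u$. Then $r$ is adjacent to the rest of $z(s)$, which is the first case. If $s$ were protected, $r$ would have a neighbour in $z^*(s)$, and this neighbour would form a $K_4$ with $u,v,r$.

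Otherwise $u$ and $v$ are twins. Then $z(s)=z^*(s)$ spans no edge, as there is no $K_4$. Let $G^\circ$ be the graph described in the second case. A cut of $G^\circ$ gives a cut of $G$ of equal size, on placing $u$ and $v$ with the majority of $z(s)$. So $G^\circ$ is primitive. Its integrand is $I_s$, and~\eqref{cold} gives $\lambda(s)\leq\frac{6\zeta(3)}{16}\lambda(s^\circ)$. \end{proof}

\begin{theorem}\label{four} Every state has $\lambda(s)\leq1$. Hence a primitive graph with $\ell\geq3$ loops has period at most $6\zeta(3)\,4^{\ell-3}$. \end{theorem}

\begin{proof} We induct on $n$, starting from $K_5$. By Corollary~\ref{stuck}, either a step is available, possibly after exchanging $u$ and $v$, or we may pass to $s^\circ$. Each operation lowers $n$ and does not lower $\lambda$. Now apply~\eqref{cold}. \end{proof}

\section{Decay of the broken period}\label{decay}

From here on, $C$ and $c$ denote positive absolute constants that may change from line to line.

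Deleting a vertex or an edge increases the strip number $k$ by at most one. Hence $k$ changes by a bounded amount when boundedly many vertices and edges are changed.

It is not true that $\lambda$ is small whenever $k$ is large, because exact steps lose nothing and can remove many strips. We will compensate for this with a second quantity.

\begin{definition} A \emph{neck} of a state $s$ is a set $X$ of ordinary vertices, containing $z(s)$ and disjoint from $z^*(s)$, such that the edges of $G-u-v$ leaving $X$ have exactly three distinct ends inside $X$ and exactly three outside. These ends form the \emph{inner} and \emph{outer} triples. A \emph{chain} is a sequence of necks $X_1\subset X_2\subset\cdots$ such that no edge leaves two of them. Let $\sigma(s)$ be the greatest length of a chain, and put
$$\Phi(s)=k(G)-6\sigma(s).$$
\end{definition}

Taking complements shows that $\sigma$ is unchanged when $u$ and $v$ are exchanged. A cycle through $uv$ crosses every neck, so $\sigma(s)$ is at most the length of any such cycle. If $uv$ lies in a triangle, then $\sigma(s)=0$.

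Necks can be carried back through a step. If $s\to s'$ absorbs $r$ and creates $pq$, and $X$ is a neck of $s'$ containing $p$ and $q$, then $X\cup\{r\}$ is a neck of $s$ left by the same edges. We say that $X$ \emph{lifts}. In an exact step every neck lifts.

\subsection{Exact steps}

\begin{lemma}\label{exact} If a sequence of exact steps leads from $s$ to $s'$, then $\Phi(s)\leq\Phi(s')+6$. \end{lemma}

\begin{proof} Let the states be $s=s_0,\dots,s_N=s'$, and write $z_i=z(s_i)$. Step $i$ replaces the absorbed vertex of $z_{i-1}$ by a vertex $y_i$ that lies in no earlier triple. The next step cannot absorb $y_i$, since it would create the same edge again. So for $i\geq2$ the triple $z_i$ contains $y_{i-1}$ and $y_i$. Call step $i+1$ \emph{straight} if it absorbs $y_{i-1}$, and a \emph{turn} otherwise. Let $t$ be the number of turns.

In a straight step, $y_{i-1}$ is adjacent to $y_i$ and $y_{i+1}$. Neither edge lies inside one of $z_0,\dots,z_{i-1}$, so neither was created. Consecutive straight steps therefore absorb a strip of the original graph $G$. Hence $v$ and the absorbed vertices can be partitioned into at most $2t+4$ strips. Each created edge other than the last loses an end in the following step. So the rest of $G$ is obtained from the final graph $G'$ by deleting one vertex and one edge. This gives $k(G)\leq k(G')+2t+6$.

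If step $i+1$ is a turn, then $z_{i+1}=\{y_{i-1},y_i,y_{i+1}\}$, and steps $i-1,i,i+1$ absorb the three vertices of $z_{i-2}$. In $s_{i-2}$, each of these vertices is adjacent to the vertex that replaces it, and all their ordinary neighbours lie in $z_{i-2}\cup z_{i+1}$. Thus $z_{i-2}$ is a neck of $s_{i-2}$ with outer triple $z_{i+1}$. It extends every chain lifted from $s_{i+1}$. At least $t/3$ of the turns involve pairwise disjoint sets of three steps, so $\sigma(s)\geq\sigma(s')+t/3$. \end{proof}

\subsection{Steps that produce necks}

A single inexact step can increase $\sigma$ greatly. We show that it then loses a correspondingly large factor. The argument uses Doeblin's minorization method for Markov chains.

\begin{lemma}\label{necks} Let $s\to s'$ be a step with $j=\sigma(s')-\sigma(s)\geq0$. Then $\lambda(s)\leq Ce^{-cj}\lambda(s')$. \end{lemma}

\begin{proof} Assume $j\geq2$. Let $pq$ be the created edge, and let $X_1\subset X_2\subset\cdots$ be a longest chain of $s'$. If $X_j$ contained $p$ and $q$, then $\sigma(s')-j+1$ necks would lift, which is too many. As no edge leaves two necks, both $p$ and $q$ lie outside $X_{j-1}$. In~\eqref{step}, condition on the positions of all vertices outside $X_{j-1}$.

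Consider the outer and inner triples of $X_{j-1}$, then those of $X_{j-2}$, and so on, ending with $z(s')$. Each triple separates the earlier ones from the later ones, so their positions form a Markov chain. By covariance, its transitions commute with M\"obius transformations. Fix an equilateral triple $z_0$ on a great circle; its stabilizer consists of orthogonal maps. We may then write
$$z(s')=g_0h_1h_2\cdots h_{2j-2}\,z_0,$$
where $g_0$ is fixed and the $h_i$ are independent random M\"obius transformations.

Given the outer triple of a neck, the density of the inner triple is a product. One factor comes from the edges leaving the neck, and the other is a covariant function of the inner triple alone. After normalization, the density depends only on the pattern of those edges, so there are finitely many possibilities. Each is bounded below on compact sets of triples.

Let $\nu$ be normalized Haar measure on the compact set $\{g:\frac12\leq|g'|\leq2\}$. By the previous paragraph there is an absolute $\beta>0$ such that each of the $j-1$ factors $h_i$ that cross a neck may be drawn from $\nu$ with probability $\beta$, and from some other law otherwise.

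The measure $\nu$ is invariant under orthogonal maps on both sides. Hence $\int U_g\dd\nu(g)$ sends each function to $\gamma$ times its mean value, for some constant $\gamma$. By H\"older's inequality, the mean of $U_g1$ is less than $1$ unless $g$ is orthogonal. So $\gamma<1$.

Condition on which factors are drawn from $\nu$, say $N\geq1$ of them. Condition also on the product $g$ of everything to the left of the first such factor. Averages of the operators $U_h$ are contractions of $L^{4/3}$. The expectation of $\rho_{z(s')}$ is therefore $U_g$ applied to a constant of size at most $C\gamma^N$, and the expectation of $\kappa$ is at most
$$C\gamma^N\int\psi_{pq}\,U_g1\dd x=C\gamma^N\int\psi_{g^{-1}p,\,g^{-1}q}\dd x\leq C\gamma^N .$$
The same bound holds for $N=0$, since $\kappa\leq1$. Averaging over $N$ gives $C(1-\beta+\beta\gamma)^{j-1}$. \end{proof}

\subsection{Inexact steps}

An inexact step loses something, but the loss is small if distinct vertices tend to lie close together. To obtain a uniform loss we take several steps at once, and compare with one further operation.

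To \emph{pinch} two disjoint edges $f,f'$ between ordinary vertices, delete them and join a new vertex to their four ends. No cut becomes smaller and the graph stays simple, so this turns a state $s$ into a state $s^+$. We have
\begin{equation}\label{pinch}
4\lambda(s^+)=\lambda(s)\,\E_s\left[\int\psi_f^2\psi_{f'}^2\dd x\right],\qquad \sigma(s^+)\leq\sigma(s)+2 .
\end{equation}
For the inequality, note that the new vertex lies in a triple of at most two necks of a chain. The remaining necks give a chain of $s$.

Call a step $s\to s'$ \emph{greedy} if, among the steps from $s$, it maximizes the number of edges spanned by $z(s')$.

\begin{proposition}\label{window} There is an absolute $\eta>0$ with the following property. Let $s_0\to\cdots\to s_9$ be steps, the first of which is inexact and greedy. Then
$$\lambda(s_0)\leq(1-\eta)\max\lambda(s''),$$
where $s''$ ranges over $s_9$ and the states obtained from it by pinching two of the created edges. \end{proposition}

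\begin{proof} Write $z_i=z(s_i)$. Let step $i$ absorb $x_i$ and create $f_i$, so that $z_{i-1}=f_i\cup\{x_i\}$. Call the ordinary vertices of $s_9$ \emph{permanent}. By~\eqref{factor}, $\lambda(s_0)=\lambda(s_9)\,\E_{s_9}[\Theta]$, where
$$\Theta=\int\prod_{i=1}^9\tfrac14\,\psi_{f_i}(x_i)\,\rho_{z_i}(x_i)\dd x_i .$$
Integrating in the order $x_1,x_2,\dots$ shows that $\Theta\leq1$. It is a M\"obius invariant function of boundedly many permanent vertices. Fix the positions of $z_9$, and let the others range over a compact product of spheres, \emph{with coincidences allowed}.

On this space $\Theta$ is continuous. Indeed, by Theorem~\ref{five} and Scheff\'e's lemma, $\psi_f\rho_z$ depends continuously in $L^1$ on $f$ and on the triple $z$ of distinct points. It vanishes when the ends of $f$ coincide, and otherwise $f\cup\{x\}$ is a triple of distinct points for almost every $x$. Continuity follows by bounded convergence, one variable at a time.

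Let $\Pi$ be the sum of $\int\psi_{f_i}^2\psi_{f_j}^2\dd x$ over the pairs of disjoint created edges with four permanent ends. It has at most $36$ terms, and it is lower semicontinuous by Fatou's lemma. We claim that
\begin{equation}\label{claim}\Theta=1\quad\text{implies}\quad\Pi=\infty.\end{equation}
Granting this, $\Theta\leq1-2\eta$ on the compact set $\{\Pi\leq288\}$ for some $\eta>0$. There are finitely many patterns of incidence among the $x_i$, $f_i$ and $z_i$, so $\eta$ may be taken absolute. Then $\Theta\leq1-2\eta+2\eta\,\Pi/288$ everywhere, and the proposition follows from~\eqref{pinch}.

To prove~\eqref{claim}, suppose $\Theta=1$. Place $x_9,x_8,\dots,x_1$ at random in turn, with densities proportional to $\psi_{f_i}\rho_{z_i}$. Almost surely $\kappa(f_i;z_i)=1$ for every $i$. So the ends of $f_i$ occupy two distinct points of the circle through $z_i$. For $i<9$ we have $z_i=f_{i+1}\cup\{x_{i+1}\}$, and $x_{i+1}$ almost surely avoids any circle determined before it is placed. Hence there is an outcome in which:
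\begin{enumerate}
\item[(a)] the vertices of each $z_i$ have distinct positions;
\item[(b)] two different vertices share a position only if both are permanent;
\item[(c)] for $i<9$, each end of $f_i$ other than $x_{i+1}$ has the position of an end of $f_{i+1}$.
\end{enumerate}
The first step is inexact, so some end $c_1$ of $f_1$ is not in $z_1$. By (b) and (c), $c_1$ is permanent, and every $f_i$ has a permanent end $c_i$ at the position of $c_1$. Also $c_2\neq c_1$.

Suppose both ends of $f_5$ are permanent. Then $f_5,\dots,f_9$ are five different edges of $s_9$ joining the same two positions. They form a bipartite graph with degrees at most $4$, so two of them are disjoint. The corresponding term of $\Pi$ is $\int\psi_{f_5}^4\dd x=\infty$, as required.

Otherwise each of $f_1,\dots,f_5$ has exactly one permanent end. We show that this is impossible. Let $i\leq4$. If the other end of $f_i$ were some $x_j\neq x_{i+1}$, then by (b) and (c) it would also be an end of $f_{i+1}$. Both edges survive until $x_j$ is absorbed, so $c_i$ and $c_{i+1}$ would be different members of $z_j$, contrary to (a). Hence
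$$f_i=x_{i+1}c_i,\qquad z_{i-1}=\{x_i,x_{i+1},c_i\}\qquad(1\leq i\leq4).$$
Since every created edge has a permanent end, $v,x_1,x_2,x_3,x_4$ is a strip in the graph $G$ of $s_0=(G,u,v)$.

In $s_1$, the triple $z_1=\{x_2,x_3,c_2\}$ spans only one edge. Indeed, $x_3c_2$ is yet to be created, and an edge $x_2c_2$ would put both $c_1$ and $c_2$ in $z_2$. Absorbing $x_2$ first would instead give the triple $\{x_1,x_3,x_4\}$, which spans two edges. It now suffices to show that this alternative is a step, since that contradicts greediness.

If it is not a step, then as in Lemma~\ref{split} there is a set $X$ containing $x_1,c_1$ and avoiding $v,u,x_2$, such that $X$ and $X\cup\{v\}$ are each left by six edges of $G$. As $c_1$ is not adjacent to $x_1$, we have $|X|\geq3$. So $x_1$ has two neighbours in $X$, for otherwise $X\setminus\{x_1\}$ would be left by at most four edges. These neighbours must be $x_3$ and $c_2$. Now $x_2$ has three neighbours in $X\cup\{v\}$, so at most four edges leave $X\cup\{v,x_2\}$. The complement of this set must be $\{u\}$. Then six edges leave $\{u,x_2\}$, so $u$ is adjacent to the absorbed vertex $x_2$. This is impossible. \end{proof}

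\subsection{Combining the estimates}

\begin{theorem}\label{decaythm} There is an absolute $\epsilon>0$ such that every state satisfies $\lambda(s)\leq Ce^{-\epsilon\Phi(s)}$. \end{theorem}

\begin{proof} Put $W(s)=\lambda(s)e^{\epsilon\Phi(s)}$. From $s$, take exact steps for as long as possible, reaching $s_0$. Then take nine greedy steps, stopping early if no step is available. Call the result $s'$, and let $j=\max(0,\sigma(s')-\sigma(s_0))$. If $j>0$, one of the greedy steps increases $\sigma$ by at least $j/9$. So Lemmas~\ref{exact} and~\ref{necks} give
\begin{equation}\label{round}\lambda(s)\leq\min(1,Ce^{-cj})\,\lambda(s'),\qquad\Phi(s)\leq\Phi(s')+C+6j .\end{equation}

If nine steps were taken, let $s''$ attain the maximum in Proposition~\ref{window}. If we stopped in the second case of Corollary~\ref{stuck}, let $s''=s^\circ$ be given by an edge of the new triangle, so that $\sigma(s'')=0$. In either case $s''$ has fewer vertices than $s$, and is protected if $s$ is. Moreover $\lambda(s')\leq\lambda(s'')$, and $\lambda(s)\leq(1-c)\lambda(s'')$. Together with~\eqref{round} and~\eqref{pinch}, this yields
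$$\lambda(s)\leq e^{-c(1+j)}\lambda(s''),\qquad\Phi(s)\leq\Phi(s'')+C(1+j).$$
For small enough $\epsilon$ it follows that $W(s)\leq W(s'')$, and we continue from $s''$.

In the remaining cases,~\eqref{round} gives $W(s)\leq CW(s')$. If $s'$ is a state on $K_5$, we are done. Otherwise we are in the first case of Corollary~\ref{stuck}. We exchange the two marked vertices, which preserves $W$, and continue. All later states are protected, so this last case occurs at most once. Hence $W$ is bounded. \end{proof}

\section{Zig-zag graphs}\label{zigzag}

\subsection{Long strips}

We treat a strip as a power of an integral operator. This point of view, with three-point functions as eigenfunctions, was applied to the zig-zags by Derkachov, Isaev and Shumilov \cite{DIS}. The symmetry in the next lemma is the one behind the Schnetz twist \cite{Census}.

A \emph{segment} is a non-negative covariant function $D(a,b;c,d)$ with degrees $\frac32,\frac52,\frac52,\frac32$. For segments $D$ and $D'$, put
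\begin{align*}
(DD')(a,b;c,d)&=\iint D(a,b;x,y)\,D'(x,y;c,d)\dd x\dd y,\\
\langle D,D'\rangle&=\cint D(a,b;c,d)\,D'(c,d;a,b).
\end{align*}
The product is again a segment, and $\langle DD',D''\rangle=\langle D,D'D''\rangle$.

\begin{example} Let
$$T(a,b;c,d)=\frac1{|ab|\,|ac|^2\,|bc|^2\,|bd|^2\,|cd|}.$$
Then $T^j$ describes a strip on $2j+2$ vertices whose first and last edges have weight $\frac12$. For $j\geq2$ we have $\langle T^j,T^j\rangle=P(Z_{4j})$. \end{example}

\begin{lemma}\label{twist} Segments commute, and $\langle D,D'\rangle^2\leq\langle D,D\rangle\langle D',D'\rangle$. \end{lemma}

\begin{proof} Four points lie on a $2$-sphere, and a double transposition preserves their complex cross-ratio. Every double transposition is thus induced by a M\"obius transformation, and so fixes the invariant function $D/T$. As $T(a,b;c,d)=T(d,c;b,a)$, every segment has this symmetry. The symmetry reverses products, so $DD'=D'D$. Also
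$$\langle D,D'\rangle=\cint\frac DT\,\frac{D'}T\;T(a,b;c,d)\,T(c,d;a,b),$$
with both quotients evaluated at $(a,b;c,d)$. The Cauchy--Schwarz inequality applies. \end{proof}

Suppose a primitive graph $G$ contains a strip $x_1,\dots,x_m$ with $m\geq30$. The \emph{state of the strip} is $(G,x_{10},x_{12})$. It is protected, and has $\sigma=0$. Its only possible step absorbs $x_{13}$, and this is a step by Corollary~\ref{stuck}. It is exact, and it shortens the strip by one vertex. Hence the broken period of this state does not depend on the length of the strip.

\begin{proposition}\label{trace} Let $G$ have $n$ vertices, and let $s$ be the state of a strip on $m\geq30$ vertices. With $j=\lfloor(m-6)/4\rfloor$,
$$4^{-n}P(G)\leq\lambda(s)\,4^{-4j}P(Z_{4j}).$$
\end{proposition}

\begin{proof} The vertices $x_3,\dots,x_{4j+4}$ carry a copy of $T^{2j}$. Integrating the rest of the integrand over the remaining vertices gives a segment $D$. Put $a_N=\langle D^NT^j,T^j\rangle$, so that $a_0=P(Z_{4j})$ and $a_1=P(G)$. Let $b_N$ be the integral obtained from $a_N$ by breaking the edge $x_{10}x_{12}$. Then $b_0=4^{4j-5}$ and $b_1=4^{n-5}\lambda(s)$, while $a_N\leq6\zeta(3)b_N$ by Lemma~\ref{start}.

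In $b_N$, hold $x_{11}$ fixed and integrate along the strip from $x_{13}$ to the first copy of $D$. The result is a covariant function of three points, namely $x_{11}$ and the two points at which $D$ is attached. Integrating through $D$ gives a covariant function of three points with the same degrees. Each copy of $D$ therefore multiplies this function by the same constant, and $b_N=b_0(b_1/b_0)^N$.

By Lemma~\ref{twist}, $a_N^2\leq a_0a_{2N}$. So $a_1/a_0\leq(a_N/a_0)^{1/N}$ whenever $N$ is a power of $2$. Letting $N\to\infty$ gives $a_1/a_0\leq b_1/b_0$, which is the assertion. \end{proof}

\begin{lemma}\label{strict} If $G$ is not a zig-zag, then the state $s$ of a strip has $\lambda(s)<1$. \end{lemma}

\begin{proof} As $s$ is protected, a sequence of steps leads from $s$ to $K_5$. In an inexact step, $\kappa<1$ almost surely, because four different vertices lie on a circle with probability zero. So if $\lambda(s)=1$, every step is exact.

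The vertex $w=x_{11}$ lies in $z^*(s)$ and is never absorbed. It therefore stays in every triple $z$, and is an end of every created edge. To undo a step, we must choose an edge inside $z$ with end $w$. In $K_5$ the two choices are symmetric. After that there is only one choice, since the other such pair is the edge that has just been removed. So there is at most one such state on $n$ vertices, up to isomorphism, and $(Z_n,0,2)$ is one. \end{proof}

\subsection{The largest period}

\begin{theorem}\label{stability} Every primitive graph $G$ on $n$ vertices satisfies $P(G)\leq Ce^{-c\,k(G)}P(Z_n)$. \end{theorem}

\begin{proof} Write $k=k(G)$. Suppose first that $k\geq n/30$. A $4$-regular graph has a cycle of length $O(\log n)$, and an edge of this cycle gives a state with $\sigma=O(\log n)$. By~\eqref{cold} and Theorem~\ref{decaythm}, $P(G)\leq Cn^Ce^{-\epsilon k}4^n$. With~\eqref{zz}, this suffices.

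Otherwise some strip has $m\geq n/k>30$ vertices. Its state has $\sigma=0$. Proposition~\ref{trace} and Theorem~\ref{decaythm} give
$$P(G)\leq Ce^{-\epsilon k}\,4^nm^{-3/2}\leq Ck^{3/2}e^{-\epsilon k}P(Z_n),$$
which again suffices. \end{proof}

\begin{theorem}\label{main} There are $\theta<1$ and $n_0$ such that $P(G)\leq\theta\,P(Z_n)$ for every primitive graph $G\not\cong Z_n$ on $n\geq n_0$ vertices. \end{theorem}

\begin{proof} Suppose not. Then there is a sequence of primitive graphs $G$, none of them a zig-zag, with $n\to\infty$ and $\liminf P(G)/P(Z_n)\geq1$. By Theorem~\ref{stability}, $k(G)$ is bounded. Passing to a subsequence, we may assume that the graphs differ only in the lengths of $l\geq1$ disjoint strips, and that all these lengths tend to infinity. Call these strips \emph{long}.

A \emph{cross-section} of a strip is a set of three edges $\{x_{i-1}x_{i+1},\,x_ix_{i+1},\,x_ix_{i+2}\}$. Two long strips are \emph{in series} if a cross-section of one and a cross-section of the other together form an edge cut. This depends neither on the cross-sections chosen nor on the lengths of the strips.

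If two long strips are in series, then $P(G)=\langle T^aD,T^bD'\rangle$ for some segments $D,D'$. By Lemma~\ref{twist} we may move pairs of vertices from one strip to the other without changing the period. The new graph is primitive by Theorem~\ref{power}. It is not a zig-zag, since changing the length of a long strip in a zig-zag gives a zig-zag. In this way we reduce one of the two strips to $30$ or $31$ vertices, and pass to a subsequence with smaller $l$. We may therefore assume that no two long strips are in series. We may also assume that the first is the longest. Let $s$ be its state.

Suppose $l=1$. Then $\lambda(s)$ is constant along the sequence, and less than $1$ by Lemma~\ref{strict}. In Proposition~\ref{trace} we have $4j=n-O(1)$. By~\eqref{zz}, $\limsup P(G)/P(Z_n)\leq\lambda(s)<1$, a contradiction.

Suppose $l\geq2$. Proposition~\ref{trace} gives $P(G)=O(\lambda(s)P(Z_n))$, so it is enough to show that $\lambda(s)\to0$. Let $e_i$ be the edge $x_{10}x_{12}$ of the $i$th long strip, with triples $z_i^*$ and $z_i$. Fix a member $G_0$ of the sequence whose long strips all have at least $30$ vertices. Let $I_0$ be its integrand with all of $e_1,\dots,e_l$ broken.

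We first check that $\cint I_0<\infty$. By Theorem~\ref{power}, we must exclude a nontrivial cut of weight at most $4$. Extend such a cut to $G_0$ by placing each end of each $e_i$ with the majority of its triple. The size of the new cut is the old weight plus the number of edges $e_i$ that it contains. So it contains at least two of them.

Now consider a strip in which $e_i$ is cut. Let $b_t=1$ if $x_tx_{t+1}$ is cut, and $b_t=0$ otherwise. The strip contributes $\sum b_t+\sum|b_t-b_{t+1}|$ edges to the cut, and $b_{10}\neq b_{11}$. This sum is at least $3$, with equality only for a cross-section. Each such strip thus contributes at least $2$ to the old weight. It follows that the cut consists of exactly two cross-sections. This was excluded, so $\cint I_0<\infty$.

For a later member $G$ of the sequence, integrate $I_s$ over the ends of $e_2,\dots,e_l$. This breaks those edges and introduces the factors $F(z_i^*,z_i)$. Then apply~\eqref{factor} to each vertex by which a long strip of $G$ exceeds that of $G_0$. These steps are exact, so each factor $\frac14\psi\rho$ is a probability density. We obtain
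$$\lambda(s)=4^{5-|V(G_0)|}\cint I_0\;\E\prod_{i=2}^lF(z_i^*,z_i),$$
where the expectation is over the positions of the additional vertices.

Send the vertex $x_{11}$ of the second strip to $\infty$, so that its triple has the form $\{\infty,a,b\}$. Inserting one more vertex replaces $(a,b)$ by $(x,a)$, where $x$ has density
$$\frac{|ab|}{4\,|xa|^3\,|xb|^2}.$$
By similarity invariance, $\log|ab|$ performs a random walk with independent, identically distributed, non-constant increments. The probability that it lies in a given bounded interval therefore tends to zero as the strip grows. By Lemma~\ref{start}, $F(z_2^*,z_2)\to0$ in probability, and every factor $F$ is at most $6\zeta(3)$. Dominated convergence gives $\lambda(s)\to0$, which completes the proof. \end{proof}

\section{Conclusion}

\subsection{Summary of the main results}

Theorem~\ref{five} bounds the cost of integrating out one vertex by $4$, and the double triangle operation attains this bound. This gave the optimal exponential rate for all primitive $\phi^4$ periods (Theorem~\ref{four}). A study of near equality then showed that only graphs built from few strips can compete with the zig-zag (Theorem~\ref{stability}), and that at large loop order each of these loses by a fixed factor (Theorem~\ref{main}).

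In particular, a large zig-zag is determined by its period and its loop number. The conjectures recorded in \cite{Crump} predict that equal periods force equal extended graph permanents and equal Hepp bounds. Both invariants depend only on the completion \cite{Crump,Hepp}, so these predictions hold for any two graphs of the same large loop number when one of them is a zig-zag.

\subsection{Future research directions}

Conjecture~\ref{conj} remains open below $n_0$. An explicit threshold would require quantitative forms of Proposition~\ref{window} and of the limit in the last proof. Formula~\eqref{kappa} is a natural starting point, since it reduces $\kappa$ to integrals of an elementary function over a hyperbolic triangle.

Much of our argument is combinatorial, or uses only conformal covariance. Its main analytic input is Theorem~\ref{five}. This suggests looking for analogues of that inequality in other settings.

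\begin{question} Does $Z_n$ also have the largest Hepp bound among primitive graphs on $n$ vertices? Does it minimize every term of the Martin sequence of \cite{PY}? \end{question}

\begin{thebibliography}{99}

\bibitem{Balduf} P.-H. Balduf. Statistics of Feynman amplitudes in $\phi^4$-theory. \emph{J. High Energy Phys.}, 11:160, 2023. arXiv:2305.13506.

\bibitem{BJ} A. R. Berg and T. Jord\'an. A proof of Connelly's conjecture on 3-connected circuits of the rigidity matroid. \emph{J. Combin. Theory Ser. B}, 88:77--97, 2003.

\bibitem{BEK} S. Bloch, H. Esnault, and D. Kreimer. On motives associated to graph polynomials. \emph{Comm. Math. Phys.}, 267:181--225, 2006.

\bibitem{GFE} M. Borinsky and O. Schnetz. Graphical functions in even dimensions. \emph{Commun. Number Theory Phys.}, 16:515--614, 2022.

\bibitem{BK} D. J. Broadhurst and D. Kreimer. Knots and numbers in $\phi^4$ theory to 7 loops and beyond. \emph{Internat. J. Modern Phys. C}, 6:519--524, 1995.

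\bibitem{BS} F. Brown and O. Schnetz. Single-valued multiple polylogarithms and a proof of the zig-zag conjecture. \emph{J. Number Theory}, 148:478--506, 2015.

\bibitem{CR} C. de Calan and V. Rivasseau. Local existence of the Borel transform in Euclidean $\Phi^4_4$. \emph{Comm. Math. Phys.}, 82:69--100, 1981.

\bibitem{Crump} I. Crump. \emph{Graph Invariants with Connections to the Feynman Period in $\phi^4$ Theory}. PhD thesis, Simon Fraser University, 2017. arXiv:1704.06350.

\bibitem{DFMP} S. Das, I. Fosberry, J. Mercer, and E. Panzer. Generating highly connected even regular graphs and the number of small cuts. arXiv:2611.37412, 2026.

\bibitem{DPP} M. D'Eramo, L. Peliti, and G. Parisi. Theoretical predictions for critical exponents at the $\lambda$-point of Bose liquids. \emph{Lett. Nuovo Cimento}, 2:878--880, 1971.

\bibitem{DIS} S. Derkachov, A. P. Isaev, and L. Shumilov. Conformal triangles and zig-zag diagrams. \emph{Phys. Lett. B}, 830:137150, 2022.

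\bibitem{FMRS} J. Feldman, J. Magnen, V. Rivasseau, and R. S\'en\'eor. Bounds on completely convergent Euclidean Feynman graphs. \emph{Comm. Math. Phys.}, 98:273--288, 1985.

\bibitem{Hepp} E. Panzer. Hepp's bound for Feynman graphs and matroids. \emph{Ann. Inst. Henri Poincar\'e D}, 10:31--119, 2023.

\bibitem{PY} E. Panzer and K. Yeats. Feynman symmetries of the Martin and $c_2$ invariants of regular graphs. \emph{Combinatorial Theory}, 5(1), 2025. arXiv:2304.05299.

\bibitem{Census} O. Schnetz. Quantum periods: a census of $\phi^4$-transcendentals. \emph{Commun. Number Theory Phys.}, 4:1--47, 2010.

\bibitem{Five} O. Schnetz. The five-twist identity for Feynman periods. arXiv:2505.02578, 2025.

\end{thebibliography}
\end{document}
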